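\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\re}{Re}

\title[Champernowne's number and Sturmian numbers]{Champernowne's number, Sturmian numbers, and Mahler's classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Champernowne's number $0.123456789101112\ldots$ is an $S$-number in Mahler's classification. Its class had remained undetermined since Mahler proved its transcendence in 1937. We also show that every Sturmian number, and every lacunary series in an integer base, is either a Liouville number or an $S$-number. These results follow from a general criterion that bounds Mahler's exponent $w_d$ linearly in $d$. The proof turns a small value of an integer polynomial into a gap in the expansion of an algebraic function, and bounds such gaps uniformly by means of the Bergman kernel.
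\end{abstract}

\maketitle

\section{Introduction}

A proof of transcendence usually contains more than it states. An argument showing that $P(\xi)\neq0$ for every nonzero integer polynomial $P$ can often be made to tell how small $P(\xi)$ may be. When $\xi$ is tied to a functional equation, as $e$ is, the resulting bound is sometimes of the best possible order. When $\xi$ is described by its digits, transcendence is more often derived from a theorem of Roth's type, and much is lost as the degree of $P$ grows.

The source of this loss is easy to see. Suppose that $|\xi-p/q|\le q^{-\mu}$ and that $P$ has degree $d$. The number $P(p/q)$ is either zero or at least $q^{-d}$ in absolute value, so comparing it with $P(\xi)$ is useful only when $d<\mu$. Beyond this range, the standard method counts the solutions of Roth's inequality for a root of $P$. It leads to exponents that are far from linear in $d$.

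In this paper, we obtain linear exponents for several classical families of numbers defined by their digits, and thereby determine their place in Mahler's classification.

Given a real number $\xi$ and an integer $d\ge1$, let $w_d(\xi)$ be the supremum of the real numbers $w$ such that
\[
0<|P(\xi)|\le H(P)^{-w}
\]
for infinitely many $P\in\Z[Y]$ of degree at most $d$. Here $H(P)$ is the largest absolute value of a coefficient of $P$. If $\xi$ is transcendental, then $w_d(\xi)\ge d$. Such a number is an \emph{$S$-number} if $w_d(\xi)=O(d)$, a \emph{$U$-number} if some $w_d(\xi)$ is infinite, and a \emph{$T$-number} otherwise. It is a \emph{Liouville number} if $w_1(\xi)=\infty$. Two numbers in different classes are algebraically independent; see \cite[Chap.~3]{Bu}.

Baker \cite{Ba} showed that a dense enough sequence of good rational approximations can be used to rule out the class $U$. Adamczewski and Bugeaud \cite{AB10,AB11} developed this into a general method, based on the quantitative Subspace Theorem, which Nguyen \cite{Ng} has recently extended. In all these works, the conclusion is that the number under study is an $S$-number \emph{or} a $T$-number. The second possibility has been excluded in very few cases. The main one is Galochkin's theorem \cite{Ga} on Mahler equations of order one, which applies to $\sum_k2^{-2^k}$; see the discussions in \cite[Sec.~5]{AF} and \cite[Sec.~1]{Ng}.

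\subsection{A criterion for $S$-numbers}

We fix an integer $b\ge2$. The height $H(c)$ of a rational number $c$ is the maximum of the absolute values of its numerator and denominator, and $\|x\|$ is the distance from $x$ to $\Z$. Given $0<\delta\le1\le\mu$, we consider two conditions on a real number $\xi$.

\begin{enumerate}
\item[(R)] For every sufficiently large real number $N$, there are integers $q\ge1$ and $i\ge0$ such that
\[
qb^i\le b^N\qquad\text{and}\qquad b^{-\mu N}\le\|qb^i\xi\|\le q^{-1}b^{-\delta N}.
\]

\item[(S)] For every $\eps>0$, there is an integer $m\ge1$ with the following property. For every sufficiently large integer $N$, we have
\[
\Bigl|D\xi-r-s\sum_{j=1}^mc_jb^{-e_j}\Bigr|\le b^{-N/\eps}
\]
for some integers $D\ge1$, $r$, and $s\neq0$ of absolute value at most $b^{\eps N}$, some integers $0\le e_j\le mN$, and some rational numbers $c_j$ such that $\log H(c_j)=o(N)$ as $N\to\infty$.
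\end{enumerate}

Condition (R) provides, at every scale, an approximation of the kind that Ridout's theorem \cite{Ri} forbids for algebraic numbers. It is a hypothesis of the type used by Baker. Condition (S) says that, at every scale, $\xi$ becomes sparse after an affine change of small height.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ such that every real number $\xi$ satisfying {\rm (R)} and {\rm (S)} is transcendental and satisfies
\[
w_d(\xi)\le\frac{c\,(d+\mu)}{\delta}\qquad\text{for every }d\ge1.
\]
In particular, $\xi$ is an $S$-number.
\end{thm}

A first consequence is the complete classification of lacunary series in an integer base.

\begin{coro}\label{coro:lac}
Let $(e_k)_{k\ge1}$ be an increasing sequence of positive integers such that $\liminf e_{k+1}/e_k>1$, and let $(c_k)_{k\ge1}$ be nonzero rational numbers such that $\log H(c_k)=o(e_k)$. Then $\xi=\sum_{k\ge1}c_kb^{-e_k}$ is an $S$-number if the ratios $e_{k+1}/e_k$ are bounded, and a Liouville number otherwise.
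\end{coro}

For bounded ratios, the best estimate we know of in the literature is $w_d(\xi)\le(2d)^{O(\log\log4d)}$. It is due to Nguyen \cite[Thm.~C]{Ng}, who extends \cite[Thm.~6.1]{AB11} and also allows algebraic bases.

The proof of Theorem~\ref{thm:main} uses neither a functional equation nor the Subspace Theorem. Its analytic ingredient is an inequality of Ridout's type for algebraic functions. For $g\in\C(z)$, let $\deg g$ be its degree as a self-map of $\mathbb P^1$, let $\nu(g)$ be the number of its distinct poles in $\C$, and let $\ord g$ be its order at $0$.

\begin{prop}\label{prop:gap}
There is an absolute constant $c_1\ge1$ with the following property. Let $Q\in\C[z,Y]$ be irreducible, of degree $d\ge2$ in $Y$ and $h$ in $z$. Then every $g\in\C(z)$ with no pole at $0$ satisfies
\[
\ord Q(z,g(z))\le\deg g+\nu(g)+c_1dh.
\]
\end{prop}

Analogues of Roth's theorem over $\C(z)$ go back to Uchiyama \cite{Uc}. The closest earlier results are the inequalities of Yamanoi \cite{Ya04} and McQuillan (see \cite{Gas}), of which Liu, Zhang, and Zhang \cite{LZZ} have just given a proof by curvature estimates in uniform charts. These inequalities have a factor $1+\eps$ in the main term and an error term depending on the family of curves. What we need is an error term that is linear in $dh$ with an absolute constant. We therefore give a complete proof in Section~\ref{sec:gap}.

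\subsection{Application to Champernowne and Sturmian numbers}

Let $P\in\Q[X]$ be a nonconstant polynomial taking positive integer values at the positive integers. Write $(n)_b$ for the base-$b$ expansion of $n$, and set
\[
\xi_{P,b}=0.(P(1))_b(P(2))_b(P(3))_b\cdots.
\]
For $P=X$ and $b=10$, this is Champernowne's normal number \cite{Ch}. Mahler \cite{Ma37} proved in 1937 that these numbers are transcendental and are not Liouville numbers. Baker \cite{Ba} showed in 1964 that Champernowne's number is not a $U$-number, and Amou \cite{Am} computed its irrationality exponent; see also \cite{AB10}. Whether it is an $S$-number or a $T$-number remained open.

\begin{thm}\label{thm:champ}
All the numbers $\xi_{P,b}$ are $S$-numbers. For Champernowne's number in base $b$, we have
\[
w_d(\xi_{X,b})\le18c\,(d+b)\qquad\text{for every }d\ge1.
\]
\end{thm}

Our second application lies at the other end of the scale of complexity. Let $p(n)$ be the number of distinct blocks of length $n$ in the base-$b$ expansion of $\xi$. If $\xi$ is irrational, then $p(n)\ge n+1$, and $\xi$ is called \emph{Sturmian} when equality holds for all $n$. Ferenczi and Mauduit \cite{FM} proved that Sturmian numbers are transcendental. Extending a theorem of Bundschuh \cite{Bun}, Adamczewski and Bugeaud \cite[Thm.~3.1]{AB11} proved that a Sturmian number is a Liouville number if its slope has unbounded partial quotients, and is an $S$-number or a $T$-number otherwise. We remove the last ambiguity.

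\begin{thm}\label{thm:sturm}
Let $\xi$ be an irrational real number such that $\limsup p(n)/n<2$. Then $\xi$ is either a Liouville number or an $S$-number. In particular, a Sturmian number is an $S$-number if and only if its slope has bounded partial quotients.
\end{thm}

\begin{rem}
Since $w_d(\xi)\ge d$, all our bounds have the optimal order of growth in $d$. We have not computed $c$, and the proof gives no explicit bound for the height beyond which the corresponding lower bound for $|P(\xi)|$ holds. Our method does not cover all numbers with $p(n)=O(n)$, whose expansions need not contain repetitions strong enough to give (R).
\end{rem}

\section{Background in complex analysis}\label{sec:back}

We collect here the classical results used in the proof of Proposition~\ref{prop:gap}. We set $\D_r=\{u\in\C:|u|<r\}$ and $\D=\D_1$. In this section and the next, the constants implied by $\ll$ and $\asymp$ are absolute.

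A \emph{holomorphic motion} of a set $E\subset\C$ is a family of injective maps $\Phi_u:E\to\C$, $u\in\D$, such that $\Phi_0$ is the inclusion and $u\mapsto\Phi_u(y)$ is holomorphic for every $y\in E$. The following theorem combines results of S\l odkowski \cite{Sl}, Bers and Royden \cite{BR}, and Ahlfors and Bers; see \cite[Chaps.~5 and~12]{AIM}.

\begin{thm}\label{thm:motion}
\begin{enumerate}[label=\rm(\roman*)]
\item Every holomorphic motion of a subset of $\C$ extends to a holomorphic motion $(\Phi_u)$ of $\C$. A holomorphic motion of $\C$ is jointly continuous, each $\Phi_u$ is a quasiconformal homeomorphism of $\C$, and its Beltrami coefficient is a holomorphic function of $u$ with values in the open unit ball of $L^\infty(\C)$.

\item Let $u\mapsto\beta_u$ be a holomorphic map from $\D$ to this ball, such that $\beta_0=0$ and every $\beta_u$ vanishes outside $\D$. The quasiconformal homeomorphisms $W_u$ of $\C$ with Beltrami coefficient $\beta_u$, normalized by $W_u(v)=v+O(1/v)$ at infinity, form a holomorphic motion of $\C$.
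\end{enumerate}
\end{thm}

In (ii), the map $W_u$ is univalent outside $\overline\D$, so Koebe's theorem gives $|W_u(v)|\le2$ for $|v|\le1$. We also need Landau's theorem in the following form \cite{He}.

\begin{thm}\label{thm:landau}
If $G:\D\to\C\setminus\{0,1\}$ is holomorphic, then
\[
|G'(0)|\ll|G(0)|\bigl(1+\bigl|\log|G(0)|\bigr|\bigr).
\]
\end{thm}

Finally, let $\mathcal D\subset\C^2$ be a bounded domain, with coordinates $(u,v)$. Its Bergman kernel on the diagonal is $K_{\mathcal D}(x)=\sup|f(x)|^2$, where $f$ ranges over the holomorphic functions on $\mathcal D$ of $L^2$-norm at most $1$. The volume form $K_{\mathcal D}\,|du\wedge dv|^2$ is invariant under biholomorphisms. The next lemma is standard; compare \cite{Ye}.

\begin{lem}\label{lem:bergman}
Suppose that $\D_{1/4}^2\subset\mathcal D\subset\D_2^2$, and set $L=\log K_{\mathcal D}$. At the origin, $L$ and its derivatives of order at most $3$ are $\ll1$, and $L_{v\bar v}\gg1$.
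\end{lem}

\begin{proof}
The function $K=K_{\mathcal D}$ is the restriction to the diagonal of a kernel $K(x,y)$, holomorphic in $(x,\bar y)$, such that $|K(x,y)|^2\le K(x)K(y)$. The mean value inequality gives $K\ll1$ on $\D_{1/8}^2$. By Cauchy's estimates, the derivatives of $K$ of order at most $3$ are $\ll1$ at the origin. Testing with a constant function gives $K(0)\gg1$, which proves the first assertion. Moreover, $K(0)L_{v\bar v}(0)$ is the supremum of $|f_v(0)|^2$ over the functions $f$ of norm at most $1$ that vanish at $0$. Testing with a multiple of $v$ proves the second assertion.
\end{proof}

\section{Proof of Proposition~\ref{prop:gap}}\label{sec:gap}

We proceed in three steps. We begin by uniformizing the complement of the curve $Q=0$ by domains of bounded shape. The Bergman kernel then provides a substitute for the derivative of $g-\theta$ that does not depend on the choice of the root $\theta$ of $Q$. We conclude by counting its zeros and poles with Green's formula.

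Let $a(z)$ be the leading coefficient of $Q$ with respect to $Y$. Let $\Sigma_0\subset\C$ consist of $0$, $1$, and the zeros of $a$ and of the discriminant of $Q$. Since $Q$ is irreducible and $d\ge2$, we have $h\ge1$, $\#\Sigma_0\le3dh$, and $Q(z,g(z))\not\equiv0$. Set
\[
\mathcal B=\C\setminus\Sigma_0,\qquad\mathcal X=\{(z,Y)\in\mathcal B\times\C:Q(z,Y)\neq0\}.
\]
Let $\rho\,|dz|$ be the hyperbolic metric of $\mathcal B$, normalized so that every universal covering $\varpi:\D\to\mathcal B$ satisfies $\rho(\varpi(u))|\varpi'(u)|=(1-|u|^2)^{-1}$. By the Gauss--Bonnet formula,
\begin{equation}\label{eq:area}
\int_{\mathcal B}\rho^2=\frac\pi2(\#\Sigma_0-1)\ll dh.
\end{equation}

\subsection{Uniformization}

The following construction is due to Bers \cite{Be}; see also Griffiths \cite{Gr}. We recall it in order to check that the constants do not depend on $Q$. Holomorphic motions were used for a related purpose by Yamanoi \cite{Ya13}.

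\begin{lem}\label{lem:unif}
For every $(z_0,Y_0)\in\mathcal X$, there are a domain $\mathcal D$ with $\D_{1/4}^2\subset\mathcal D\subset\D\times\D_2$ and a holomorphic universal covering
\[
\Psi:\mathcal D\to\mathcal X,\qquad\Psi(u,v)=(\varpi(u),\psi(u,v)),
\]
such that $\Psi(0,0)=(z_0,Y_0)$ and $\varpi:\D\to\mathcal B$ is a universal covering.
\end{lem}

\begin{proof}
Choose $\varpi$ with $\varpi(0)=z_0$. The roots of $Q(\varpi(u),Y)$ are $d$ holomorphic functions on $\D$ that are distinct at every point. They define a holomorphic motion of the set $E$ of roots of $Q(z_0,Y)$. Extend it to a holomorphic motion $(\Phi_u)$ of $\C$. Since $d\ge2$, there is a universal covering $\lambda:\D\to\C\setminus E$ with $\lambda(0)=Y_0$. Let $\beta_u$ be the Beltrami coefficient of $\Phi_u\circ\lambda$, extended by $0$ outside $\D$, and let $W_u$ be given by Theorem~\ref{thm:motion}(ii). Define
\[
\mathcal D=\{(u,W_u(v)):u,v\in\D\},\qquad\psi(u,W_u(v))=\Phi_u(\lambda(v)).
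\]
The map $(u,v)\mapsto(u,W_u(v))$ is a homeomorphism from $\D^2$ onto the open set $\mathcal D$. The map $(u,v)\mapsto(\varpi(u),\Phi_u(\lambda(v)))$ is a covering of $\mathcal X$. Hence $\Psi$ is a topological universal covering.

For $|v|\le1$, we have $|W_u(v)|\le2$, so Schwarz's lemma gives $|W_u(v)-v|\le3|u|$. By a winding number argument, $W_u(\D)\supset\D_{1/4}$ when $|u|<1/4$. This proves the two inclusions.

It remains to see that $\psi$ is holomorphic. It is holomorphic in its second variable, because $W_u$ and $\Phi_u\circ\lambda$ have the same Beltrami coefficient on $\D$. Fix $(u_0,v_0)\in\D^2$ and write, for $(u,t)$ near $(u_0,0)$,
\[
f(u,t)=\psi(u,W_u(v_0)+t)=\sum_{k\ge0}f_k(u)t^k.
\]
Let $v_n\to v_0$ with $v_n\neq v_0$. The functions $t_n(u)=W_u(v_n)-W_u(v_0)$ are holomorphic, have no zero, and tend to $0$ uniformly near $u_0$. The functions $f(u,t_n(u))=\Phi_u(\lambda(v_n))$ are holomorphic too. By Cauchy's estimates, $f_k$ is the uniform limit of
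\[
t_n^{-k}\Bigl(f(u,t_n)-\sum_{j<k}f_jt_n^j\Bigr).
\]
By induction, every $f_k$ is holomorphic, and hence so is $f$.
\end{proof}

\subsection{Two auxiliary functions}

Let $\Sigma\subset\mathbb P^1$ be the finite set consisting of $\Sigma_0$, $\infty$, the poles of $g$, and the zeros of $Q(z,g(z))$. Set $\Omega=\mathbb P^1\setminus\Sigma$. We write $\partial$ and $\bar\partial$ for $\partial/\partial z$ and $\partial/\partial\bar z$.

\begin{lem}\label{lem:eta}
There are smooth functions $\eta:\Omega\to\C$ and $\omega:\Omega\to\R_{>0}$ such that, with $E=|\eta|^2+\omega$, the following estimates hold on $\Omega$.
\begin{enumerate}[label=\rm(\alph*)]
\item $|\bar\partial\eta|\ll\rho\sqrt E$.
\item $|\partial\bar\partial\log\omega|\ll\rho^2E/\omega$.
\item If $\theta$ and $\theta^*$ are two distinct local roots of $Q$ and $F=(g-\theta)/(\theta^*-\theta)$, then
\[
\sqrt E\ll|g-\theta|\Bigl(|F'/F|+\rho\bigl(1+\bigl|\log|F|\bigr|\bigr)\Bigr).
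\]
\end{enumerate}
\end{lem}

\begin{proof}
The universal covering of $\mathcal X$ is unique up to biholomorphism. Its Bergman volume form therefore descends to a volume form $e^{\Lambda}|dz\wedge dY|^2$ on $\mathcal X$. For every covering $\Psi$ as in Lemma~\ref{lem:unif}, with $L=\log K_{\mathcal D}$, we have
\begin{equation}\label{eq:LL}
\Lambda\circ\Psi=L-\log|\varpi'\psi_v|^2.
\end{equation}
In particular, the complex Hessian of $\Lambda$ pulls back to that of $L$, and $\Lambda_{Y\bar Y}>0$. Set $\tau=-\Lambda_{z\bar Y}/\Lambda_{Y\bar Y}$. Then $\partial_z+\tau\partial_Y$ is the lift of $\partial_z$ that is orthogonal to $\partial_Y$ for this Hessian, that is, the horizontal lift in the sense of \cite{Sc}. We define
\[
\eta(z)=g'(z)-\tau(z,g(z)),\qquad\omega(z)=\rho(z)^4e^{-\Lambda(z,g(z))}.
\]

Fix $z_0\in\Omega$ and apply Lemma~\ref{lem:unif} to the point $(z_0,g(z_0))$. Near $u=0$, we have $g(\varpi(u))=\psi(u,v(u))$ for a holomorphic function $v$ with $v(0)=0$. The horizontal lift of $\partial_u$ is $\partial_u+t\partial_v$, where $t=-L_{u\bar v}/L_{v\bar v}$. Hence $\tau\circ\Psi=(\psi_u+t\psi_v)/\varpi'$. The function $J(u)=\psi_v(u,v(u))/\varpi'(u)$ is holomorphic and has no zero. Using \eqref{eq:LL}, we obtain
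\begin{equation}\label{eq:local}
\eta\circ\varpi=J\cdot\bigl(v'-t(u,v)\bigr),\qquad
\omega\circ\varpi=\frac{|J|^2e^{-L(u,v)}}{(1-|u|^2)^4}.
\end{equation}

We now evaluate everything at $u=0$, where $|\varpi'|=1/\rho$. By Lemma~\ref{lem:bergman}, $t$ and its first derivatives are $\ll1$ at the origin. Thus \eqref{eq:local} gives
\[
\omega\asymp|J|^2,\qquad\sqrt E\asymp|J|(1+|v'|),
\]
as well as
\[
|\partial_{\bar u}(\eta\circ\varpi)|\ll|J|(1+|v'|),\qquad
|\partial_u\partial_{\bar u}\log(\omega\circ\varpi)|\ll1+|v'|^2.
\]
This proves (a) and (b).

To prove (c), continue $\theta\circ\varpi$ and $\theta^*\circ\varpi$ to $\D$. The function
\[
G=\frac{\psi-\theta\circ\varpi}{\theta^*\circ\varpi-\theta\circ\varpi}
\]
is holomorphic on $\D_{1/4}^2$ and omits $0$ and $1$. Moreover, $G(u,v(u))=F(\varpi(u))$. At the origin, Theorem~\ref{thm:landau} gives
\[
|G_u|+|G_v|\ll|F|\bigl(1+\bigl|\log|F|\bigr|\bigr).
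\]
Since $|J|=\rho\,|\theta^*-\theta|\,|G_v|$ and $G_vv'=F'\varpi'-G_u$, we also have
\[
\sqrt E\ll|\theta^*-\theta|\bigl(|F'|+\rho|G_u|+\rho|G_v|\bigr).
\]
The last two estimates imply (c).
\end{proof}

\begin{lem}\label{lem:sub}
Set $V=\bar\eta\,\bar\partial\eta/E$. Then $|V|\ll\rho$, and there is an absolute constant $c_0$ such that
\[
\partial\bar\partial\log E\ge2\re\partial V-c_0\rho^2\qquad\text{on }\Omega.
\]
\end{lem}

\begin{proof}
Set $\kappa=\bar\partial\eta$. By (a) and (b) of Lemma~\ref{lem:eta}, we only have to prove that
\begin{equation}\label{eq:sub}
\partial\bar\partial\log E\ge2\re\partial V-\frac{\omega|\kappa|^2}{E^2}+\frac\omega E\,\partial\bar\partial\log\omega.
\end{equation}
No term changes if $(\eta,\omega)$ is replaced by $(f\eta,|f|^2\omega)$, with $f$ holomorphic and nonvanishing. We may thus assume that $\omega=1$ and $\partial\omega=0$ at the point under consideration. At this point, direct differentiation gives
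\[
\partial\bar\partial\log E=\frac{|\partial\eta|^2+|\kappa|^2}{E^2}+\frac{\partial\bar\partial\omega}{E}+2\re Z,
\qquad
\partial V=\frac{|\kappa|^2}{E^2}+Z,
\]
where $Z=\bar\eta\,\partial\kappa/E-\bar\eta^2\kappa\,\partial\eta/E^2$. The left-hand side of \eqref{eq:sub} therefore exceeds the right-hand side by $|\partial\eta|^2/E^2$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:gap}}

For $x\in\Sigma$, let $t_x$ be the local coordinate $z-x$, or $1/z$ if $x=\infty$. Set
\[
m_x=\max_\theta\ord_x(g-\theta)\in\Q,
\]
where $\theta$ ranges over the roots of $Q$ in the field of Puiseux series in $t_x$. We claim that
\begin{equation}\label{eq:sum}
\sum_{x\in\Sigma}(m_x-1)\le\frac{c_0}{\pi}\int_{\mathcal B}\rho^2.
\end{equation}

Apply Lemma~\ref{lem:eta}(c) near $x$, with a root $\theta$ that realizes $m_x$. Since $F$ is a nonzero convergent Puiseux series, we have $F'/F=O(1/|t_x|)$ and $\log|F|=O(\log(1/|t_x|))$. We also have $\rho=O(1/|t_x|)$. The mean value $M_x(r)$ of $\log E$ on the circle $|t_x|=r$ thus satisfies
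\[
M_x(r)\le2(m_x-1)\log r+o(\log(1/r))\qquad\text{as }r\to0.
\]
It follows that
\begin{equation}\label{eq:flux}
\limsup_{r\to0}\,rM_x'(r)\ge2(m_x-1).
\end{equation}
Indeed, if $rM_x'(r)\le2(m_x-1)-\eps$ for all small $r$, integration would give $M_x(r)\ge2(m_x-1)\log r+\eps\log(1/r)-O(1)$.

Let $\Omega'$ be the complement in $\mathbb P^1$ of small disks $|t_x|\le r_x$, $x\in\Sigma$. By Green's formula and Lemma~\ref{lem:sub},
\[
2\pi\sum_{x\in\Sigma}r_xM_x'(r_x)=-4\int_{\Omega'}\partial\bar\partial\log E
\le4c_0\int_{\mathcal B}\rho^2+8\,\Bigl|\int_{\Omega'}\partial V\Bigr|.
\]
By Stokes' theorem, the last term is $\ll\int_{\partial\Omega'}\rho\,|dz|$. This hyperbolic length tends to $0$ with the radii $r_x$, whether $x$ is a point of $\mathcal B$ or a cusp. Together with \eqref{eq:flux}, this proves \eqref{eq:sum}.

We now bound the terms of \eqref{eq:sum} with $x\neq0$ from below. If $x\in\Sigma$ lies in $\mathcal B$ and is not a pole of $g$, then $m_x\ge1$. There remain at most $\#\Sigma_0+\nu(g)$ points. At such a point, every root $\theta$ satisfies $\ord_x\theta\ge-\ord_xa$ if $x\neq\infty$, and $\ord_x\theta\ge-h$ if $x=\infty$. The sum of the corresponding $m_x$ is therefore at least $-\deg g-2h$. By \eqref{eq:area} and \eqref{eq:sum}, there is an absolute constant $c_0'$ such that
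\[
m_0\le\deg g+\nu(g)+c_0'dh.
\]

Finally, let $\theta_1,\ldots,\theta_d$ be the Puiseux roots of $Q$ at $0$, with $\ord(g-\theta_1)=m_0$. For $j\ge2$, we have $\ord(g-\theta_j)\le\ord(\theta_1-\theta_j)$, whence
\[
\ord Q(z,g)\le m_0+\ord Q_Y(z,\theta_1).
\]
On the smooth projective model of the curve $Q=0$, the functions $z$ and $Y$ have degrees $d$ and $h$. The nonzero function $Q_Y(z,Y)$ thus has at most $2dh$ poles, and as many zeros. Hence $\ord Q_Y(z,\theta_1)\le2dh$, and the proposition holds with $c_1=c_0'+2$.\qed

\section{Proof of Theorem~\ref{thm:main}}

We first set up a ring in which large powers of $b$ behave like monomials, and show that linear relations between integers can be imitated by polynomials in these monomials. From a polynomial that is too small at $\xi$, we then build a configuration in $\C(z)$. Proposition~\ref{prop:gap} shows that this configuration cannot exist.

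The idea of treating the terms of a sparse sum as separate variables comes from Corvaja and Zannier \cite{CZ}. The use of large boxes of monomials with negligible boundary is familiar from Steinmetz's work on moving targets \cite{St}.

\subsection{A transference lemma}\label{sec:transfer}

Fix a nonprincipal ultrafilter on an infinite set of positive integers $N$. All limits in this subsection and the next are taken along it, unless stated otherwise. We identify two real sequences $(x_N)$ that agree on a set of the ultrafilter. The \emph{size} of $x=(x_N)$ is
\[
\sz x=\lim\frac{\log_b|x_N|}{N}\in[-\infty,+\infty].
\]
The elements of size less than $+\infty$ form a ring $\mathcal M$. On this ring,
\[
\sz(xy)=\sz x+\sz y,\qquad\sz(x+y)\le\max(\sz x,\sz y),
\]
with equality in the second relation when $\sz x\neq\sz y$.

The rational sequences with $\log H(x_N)/N\to0$ form a subfield $\K$ of $\mathcal M$, whose nonzero elements have size $0$. The rational sequences in $\mathcal M$ whose denominators are $b^{o(N)}$ form a $\K$-algebra $\mathcal Z$. Since a nonzero integer has absolute value at least $1$,
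\begin{equation}\label{eq:liouville}
\sz x\ge0\qquad\text{for every }x\in\mathcal Z\setminus\{0\}.
\end{equation}

Let $\Gamma$ be a finitely generated dense subgroup of $\R$, with basis $\gamma_1,\ldots,\gamma_l$. Let $e\mapsto T^e$ be the homomorphism from $\Gamma$ to the units of $\mathcal M$ that sends $\gamma_j$ to $(b^{\lfloor\gamma_jN\rfloor})_N$. Then $\sz T^e=e$, and $T^e\in\mathcal Z$ for $e\ge0$. If $(e_N)$ is a sequence of integers with $e_N/N\to e\in\Gamma$, then $(b^{e_N})\in\K^\times T^e$.

The $T^e$ have distinct sizes, so they form a $\K$-basis of a subring $R$ of $\mathcal M$. The size of a nonzero element of $R$ is its largest exponent. We let $R_+$ be the $\K$-span of the $T^e$ with $e\ge0$.

\begin{lem}\label{lem:transfer}
Let $a_1,\ldots,a_m\in\mathcal Z$ and $\phi_1,\ldots,\phi_m\in R$, and set $a_0=\sum_{j=1}^m\phi_ja_j$. Let $\eps>0$, and let $k\in\{0,\ldots,m\}$ be such that $\sz a_k>-\infty$. Then there are $A_1,\ldots,A_m\in R_+$ such that, with $A_0=\sum_{j=1}^m\phi_jA_j$,
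\[
\sz A_j\le\sz a_j+\eps\quad(0\le j\le m)\qquad\text{and}\qquad\sz A_k\ge\sz a_k.
\]
\end{lem}

\begin{proof}
Consider the $\K$-subspace $\mathcal W=\mathcal Z+\{x\in\mathcal M:\sz x\le-\eps\}$. By \eqref{eq:liouville}, no element of $\mathcal W$ has its size in $(-\eps,0)$. Set $J=(\sz a_k,\sz a_k+\eps)$. The elements $T^{-e}a_k$, $e\in\Gamma\cap J$, have distinct sizes in $(-\eps,0)$. They are thus linearly independent modulo $\mathcal W$.

Set $\phi_0=-1$ and write $\phi_j=\sum_{f\in F}\phi_{j,f}T^f$ for $0\le j\le m$, where $F\subset\Gamma$ is finite. We have $T^{-e}a_j\in\mathcal W$ in each of the following cases:
\begin{equation}\label{eq:cases}
e\ge\sz a_j+\eps;\qquad j\ge1\text{ and }e\le0;\qquad j=0\text{ and }e\le\min F.
\end{equation}
In particular, there is a bounded interval $I$ such that $T^{-e}a_j\in\mathcal W$ for all $j$ and all $e\in\Gamma\setminus I$.

For a finite set $X\subset\Gamma$, set $\partial X=\{e\in X:e+F-F\not\subset X\}$. We claim that $X$ can be chosen so that
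\begin{equation}\label{eq:folner}
\#(X\cap J)>(m+1)\,\#(\partial X\cap I).
\end{equation}
Let $X_0$ be a box in $\Gamma\simeq\Z^l$, so large that $\eps\,\#X_0>(m+1)\,|I|\,\#\partial X_0$. Then
\[
\int_\R\Bigl(\#\bigl((X_0+t)\cap J\bigr)-(m+1)\,\#\bigl((\partial X_0+t)\cap I\bigr)\Bigr)dt>0.
\]
The integrand is a step function, so it is positive on some open interval. This interval contains an element $t$ of $\Gamma$, and $X=X_0+t$ satisfies \eqref{eq:folner}.

By \eqref{eq:folner}, there is a $\K$-linear form $\ell$ on $\mathcal M$ that vanishes on $\mathcal W$ and on all the $T^{-e}a_j$ with $e\in\partial X$, but not on all the $T^{-e}a_k$ with $e\in X\cap J$. We set
\[
A_j=\sum_{e\in X}\ell(T^{-e}a_j)\,T^e,\qquad0\le j\le m.
\]
By \eqref{eq:cases}, we have $\sz A_j\le\sz a_j+\eps$ for all $j$, and $A_j\in R_+$ for $j\ge1$. As $A_k$ has an exponent in $J$, we also have $\sz A_k\ge\sz a_k$.

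It remains to check that $\sum_{j=0}^m\phi_jA_j=0$. The coefficient of $T^e$ in this sum is
\[
\sum_{j=0}^m\ \sum_{f\in F,\ e-f\in X}\phi_{j,f}\,\ell(T^{f-e}a_j).
\]
If $e-F\subset X$, it equals $\ell\bigl(T^{-e}\sum_{j=0}^m\phi_ja_j\bigr)=0$. Otherwise, every $e-f$ that lies in $X$ lies in $\partial X$, and all the terms vanish.
\end{proof}

\subsection{From numbers to rational functions}

Let $\xi$ satisfy (R) and (S), and fix $d\ge1$. Set $c=52c_1$ and $w=c(d+\mu)/\delta$. We shall derive a contradiction from the following assumption.

\begin{enumerate}
\item[($*$)] For infinitely many integers $N\ge1$, there is a nonzero $P_N\in\Z[Y]$ of degree at most $d$ such that $H(P_N)\le b^N$ and $|P_N(\xi)|\le b^{-wN}$.
\end{enumerate}

This will show both that $\xi$ is not algebraic of degree at most $d$ and that $w_d(\xi)\le w$. Let $\mathcal L$ be the finite set of the numbers $2^j$, $j\in\Z$, that lie in $[1/d,\,12c_1d/\delta]$.

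\begin{lem}\label{lem:model}
Assume $(*)$. Then there are an integer $M\ge1$, a polynomial $\varphi\in\C[z]$, a nonzero polynomial $Q\in\C[z,Y]$, and rational functions $g_n\in\C(z)$, $n\in\mathcal L$, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $\deg_YQ\le d$, $\deg_zQ\le2M$, and $\ord Q(z,\varphi)\ge wM$.
\item For every $n\in\mathcal L$, we have $\deg g_n\le2nM$ and
\[
\deg g_n+\nu(g_n)+\tfrac12\delta nM\le\ord(\varphi-g_n)\le(\mu+2)nM.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\eps>0$ such that
\[
\eps\le\frac{\delta}{20d},\qquad\frac1\eps\ge w+1,\qquad\frac1\eps>(\mu+1)\max\mathcal L.
\]
Note that $\eps\le\delta n/20$ for every $n\in\mathcal L$. We use the notation of Section~\ref{sec:transfer}, with an ultrafilter on the set of integers $N$ given by $(*)$.

Condition (S) provides sequences $D$, $r$, $s$, and $\phi=\sum_jc_jb^{-e_j}$ such that $y=D\xi-r-s\phi$ has size at most $-1/\eps$. For each $n\in\mathcal L$, Condition (R), applied with $nN$ in place of $N$, provides sequences $q$ and $i$. We let $\Gamma$ be generated by $1$, $\sqrt2$, the limits of the $e_j/N$, and the limits of the $i/N$ for $n\in\mathcal L$. Then $\phi\in R$ and $\sz\phi\le0$.

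\smallskip
\noindent\emph{The small polynomial.}
Set $P=(P_N)$. Since $s\neq0$, the polynomial $D^dP((r+sY)/D)$ is nonzero. Its coefficients lie in $\mathcal Z$ and have size at most $1+d\eps$. Its value at $\phi$ is $D^dP(\xi-y/D)$. As $P(\xi-y/D)-P(\xi)$ has size at most $1-1/\eps\le-w$, this value has size at most $d\eps-w$. We apply Lemma~\ref{lem:transfer} to these coefficients and to the powers of $\phi$, taking for $a_k$ a nonzero coefficient. We obtain $B_0,\ldots,B_d\in R_+$, not all zero, such that
\begin{equation}\label{eq:B}
\sz B_j\le\frac32,\qquad\sz\sum_{j=0}^dB_j\phi^j\le\frac12-w.
\end{equation}

\smallskip
\noindent\emph{The rational approximations.}
Fix $n\in\mathcal L$, and let $p$ be the sequence of the integers nearest to $qb^i\xi$. Set $\sigma=\sz q$ and $\iota=\lim i/N$. Then $\sigma,\iota\ge0$, $\sigma+\iota\le n$, and
\[
-\mu n\le\sz(qb^i\xi-p)\le-\sigma-\delta n.
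\]
Consider
\[
a_0=D(qb^i\xi-p)-qb^iy=T^\iota\phi\cdot(qsb^iT^{-\iota})-(Dp-qb^ir).
\]
Since $0\le\sz D\le\eps$ and $\sz(qb^iy)<-\mu n$, we have $-\mu n\le\sz a_0\le-\sigma-\delta n+\eps$. The elements $qsb^iT^{-\iota}$ and $Dp-qb^ir$ lie in $\mathcal Z$, and the first has size at most $\sigma+\eps$. Lemma~\ref{lem:transfer}, with $k=0$, gives $A,A'\in R_+$ such that $U=AT^\iota\phi-A'$ satisfies
\begin{equation}\label{eq:U}
\sz A\le\sigma+2\eps,\qquad-\mu n\le\sz U\le-\sigma-\delta n+2\eps<0.
\end{equation}
Thus $U\notin R_+$, so that $A\neq0$. Setting $\alpha=\sz A\ge0$, we also get $\sz A'\le\alpha+\iota$.

\smallskip
\noindent\emph{Specialization.}
The coefficients of the finitely many elements of $R$ considered above generate a finitely generated subfield $\K_0$ of $\K$, which we embed into $\C$. For an integer $M\ge1$, let $\Theta$ be the homomorphism from $\bigoplus_e\K_0T^e$ to $\C[z,z^{-1}]$ that extends this embedding and sends $T^{\gamma_j}$ to $z^{-\lfloor\gamma_jM\rfloor}$. For fixed $e\in\Gamma$, we have $\Theta(T^e)=z^{-eM+O(1)}$ as $M\to\infty$. Hence, for fixed $x\neq0$ and large $M$,
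\[
\ord\Theta(x)=-M\sz x+O(1).
\]
Moreover, $\Theta(x)\in\C[z^{-1}]$ if $x\in R_+$, and $\Theta(x)\in\C[z]$ if $\sz x\le0$.

We take $M$ large and set
\[
\varphi=\Theta(\phi),\qquad Q=z^{2M}\sum_{j=0}^d\Theta(B_j)Y^j,\qquad g_n=\frac{\Theta(A')}{\Theta(AT^\iota)}.
\]
Property (a) follows from \eqref{eq:B}. Since $\varphi-g_n=\Theta(U)/\Theta(AT^\iota)$, we have
\[
\ord(\varphi-g_n)=M(\alpha+\iota-\sz U)+O(1)>0.
\]
In particular, $0$ is not a pole of $g_n$, and its poles in $\C$ are zeros of $\Theta(A)$. Therefore
\[
\deg g_n\le M(\alpha+\iota)+O(1),\qquad\nu(g_n)\le M\alpha+O(1).
\]
By \eqref{eq:U}, we have $\alpha+\iota\le\frac{11}{10}n$, $-\sz U\le\mu n$, and $-\sz U-\alpha\ge\delta n-4\eps\ge\frac45\delta n$. Property (b) follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main}}

Assume $(*)$ and apply Lemma~\ref{lem:model}. Let $Q_1$ be an irreducible factor of $Q$, of degree $d_1$ in $Y$ and $h_1$ in $z$, and set $\kappa=h_1+d_1M/d$. The sum of the numbers $\kappa$ over all the factors, counted with multiplicity, is at most $3M$. It is thus enough to prove that
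\begin{equation}\label{eq:factor}
\ord Q_1(z,\varphi)\le17c_1(d+\mu)\kappa/\delta.
\end{equation}
Indeed, summing over the factors then gives $w\le51c_1(d+\mu)/\delta$, which contradicts the definition of $w$.

If $d_1=0$, then $\ord Q_1\le h_1$ and \eqref{eq:factor} holds. Otherwise, $M/d\le\kappa\le3M$. Since $\varphi$ and $g_n$ are regular at $0$, we have
\begin{equation}\label{eq:compare}
\ord Q_1(z,g_n)<\ord(\varphi-g_n)\ \Longrightarrow\ \ord Q_1(z,\varphi)=\ord Q_1(z,g_n).
\end{equation}

Suppose that $d_1=1$. Choose $n\in\mathcal L$ such that $2\kappa/\delta<nM\le4\kappa/\delta$. If $Q_1(z,g_n)=0$, then
\[
\ord Q_1(z,\varphi)\le h_1+\ord(\varphi-g_n)\le h_1+(\mu+2)nM.
\]
If not, then $\ord Q_1(z,g_n)\le h_1+\deg g_n<\ord(\varphi-g_n)$, and \eqref{eq:compare} gives the same bound. In both cases, $\ord Q_1(z,\varphi)\le13\mu\kappa/\delta$.

Suppose that $d_1\ge2$. Choose $n\in\mathcal L$ such that $2c_1d\kappa/\delta<nM\le4c_1d\kappa/\delta$. Proposition~\ref{prop:gap} gives
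\[
\ord Q_1(z,g_n)\le\deg g_n+\nu(g_n)+c_1d\kappa<\ord(\varphi-g_n).
\]
Since $\nu(g_n)\le\deg g_n\le2nM$, it follows from \eqref{eq:compare} that
\[
\ord Q_1(z,\varphi)\le4nM+c_1d\kappa\le17c_1d\kappa/\delta.
\]
This proves \eqref{eq:factor}, and the theorem.\qed

\section{Lacunary series and Champernowne numbers}

\begin{proof}[Proof of Corollary~\ref{coro:lac}]
Choose $\lambda>1$ such that $e_{k+1}\ge\lambda e_k$ for large $k$. Let $\xi_k$ be the $k$th partial sum of the series, and let $q_k$ be the product of the denominators of $c_1,\ldots,c_k$. Since $e_1+\cdots+e_k=O(e_k)$, we have $\log q_k=o(e_k)$. Moreover, $q_kb^{e_k}\xi_k\in\Z$ and $|\xi-\xi_k|=b^{-e_{k+1}(1+o(1))}$. Hence
\begin{equation}\label{eq:lac}
\|q_kb^{e_k}\xi\|=b^{-(e_{k+1}-e_k)(1+o(1))}.
\end{equation}
This shows that $\xi$ is irrational, and that it is a Liouville number if the ratios $e_{k+1}/e_k$ are unbounded.

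Suppose now that $e_{k+1}\le\Lambda e_k$ for large $k$. Given a large $N$, let $k$ be the largest index with $e_k\le N/2$. Then $q_kb^{e_k}\le b^N$ and
\[
(1-1/\lambda)N/2\le e_{k+1}-e_k\le\Lambda N/2.
\]
By \eqref{eq:lac}, Condition (R) holds with $\delta=(1-1/\lambda)/3$ and $\mu=\Lambda$.

To check (S), let $k$ be the largest index with $e_k\le\eps N/2$. Take $D=s=q_kb^{e_k}$ and $r=D\xi_k$, and keep the terms $c_jb^{-e_j}$ with $j>k$ and $e_j\le(\eps+2/\eps)N$. Their number is bounded in terms of $\eps$ and $\lambda$, and the remaining terms contribute at most $b^{-N/\eps}$ to $D\xi$. Theorem~\ref{thm:main} now gives
\begin{equation}\label{eq:lacbound}
w_d(\xi)\le\frac{3c\lambda}{\lambda-1}(d+\Lambda)
\end{equation}
for every $d\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:champ}]
Following Mahler \cite{Ma37}, we sum separately the blocks formed by the values of $P$ with a given number of digits. Let $m$ be the degree of $P$ and $a$ its leading coefficient. For large $k$, let $j_k$ be the least positive integer with $P(j_k)\ge b^k$. Then $j_k\sim(b^k/a)^{1/m}$, and $P(j)$ has $k$ digits exactly when $j_{k-1}\le j<j_k$. Let $e_k$ be the total number of digits of $P(1),\ldots,P(j_k-1)$. Since $e_k-e_{k-1}=k(j_k-j_{k-1})$, the sequence $e_k$ is asymptotic to a positive multiple of $kb^{k/m}$. In particular, $e_{k+1}/e_k\to b^{1/m}$.

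With $\Delta P(X)=P(X+1)-P(X)$, set
\[
S_k(j)=\sum_{l\ge0}P(j+l)\,b^{-k(l+1)}=\sum_{n=0}^m\frac{\Delta^nP(j)}{(b^k-1)^{n+1}}.
\]
The values with $k$ digits contribute $b^{-e_{k-1}}S_k(j_{k-1})-b^{-e_k}S_k(j_k)$ to $\xi_{P,b}$. For large $k_0$, the number $\xi_{P,b}$ therefore differs by a rational number from
\[
\sum_{k\ge k_0}c_kb^{-e_k},\qquad\text{where }c_k=S_{k+1}(j_k)-S_k(j_k).
\]
The first expression for $S_k$ shows that $c_k<0$. The second shows that $c_k$ is rational, with $\log H(c_k)=O(k)$. As $w_d$ is invariant under rational translations, Corollary~\ref{coro:lac} shows that $\xi_{P,b}$ is an $S$-number. When $P=X$, the stated bound follows from \eqref{eq:lacbound} with $\lambda=3/2$ and $\Lambda=2b$.
\end{proof}

\section{Numbers of low complexity}

We finally prove Theorem~\ref{thm:sturm}. We may assume that $\xi=0.u_1u_2\cdots$ in base $b$. The word $\mathbf u=u_1u_2\cdots$ is not eventually periodic, so $p$ is strictly increasing by the Morse--Hedlund theorem \cite{Lo}. Fix $0<\gamma<1$ such that $p(n)\le(2-\gamma)n$ for all large $n$. For every large real number $x$, there is an integer $n$ such that
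\begin{equation}\label{eq:n}
\gamma x/4\le n\le x\qquad\text{and}\qquad p(n+1)=p(n)+1.
\end{equation}
Otherwise, we would have $p(\lfloor x\rfloor)\ge2(\lfloor x\rfloor-\lceil\gamma x/4\rceil)>(2-\gamma)\lfloor x\rfloor$.

\subsection{Decomposition into two blocks}

The next lemma adapts the classical description of Sturmian words by graphs with two loops \cite{AR,FM}.

\begin{lem}\label{lem:words}
Let $n$ be a sufficiently large integer such that $p(n+1)=p(n)+1$.
\begin{enumerate}[label=\rm(\alph*)]
\item There are nonempty words $U$, $A$, and $B$ with
\[
|U|\le3n,\qquad|A|,|B|\le2n,\qquad|A|+|B|>n,
\]
such that $\mathbf u=UC_1C_2\cdots$ with every $C_j\in\{A,B\}$.
\item For some integer $t\ge1$, the prefix of $\mathbf u$ of length $13n$ contains a factor of period $t$ and of length at least $2t+\gamma n/3$.
\end{enumerate}
\end{lem}

\begin{proof}
Exactly one factor $W$ of length $n$ can be followed by two different letters. Every other factor of length $n$ determines the next letter. If a factor of length $n$ were repeated within a stretch free of occurrences of $W$, then $\mathbf u$ would be eventually periodic. Hence $W$ starts at one of any $p(n)\le2n$ consecutive positions.

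Cut $\mathbf u$ at the end of each occurrence of $W$. The prefix $U$ before the first cut has length at most $3n$. A piece between two consecutive cuts has length at most $2n$ and is determined by its first letter. There are thus two pieces $A$ and $B$, with different first letters, and both occur infinitely often.

The word $W$ is a suffix of $WA$ and of $WB$, and hence of the left-infinite words $\cdots AAA$ and $\cdots BBB$. Let $V$ be the longest common suffix of these two words, and let $\ell\ge n$ be its length. Since $A$ and $B$ are not powers of the same word, the Fine--Wilf theorem \cite{Lo} gives $\ell<|A|+|B|\le4n$. This proves (a).

The word $V$ is a suffix of $VA$ and of $VB$. It is thus a suffix of every product of pieces of total length at least $\ell$. In particular, $VA$ and $VB$ are factors of $\mathbf u$. We claim that
\begin{equation}\label{eq:AB}
|A|+|B|\le p(\ell+1).
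\end{equation}
To each factorization $C=C'C''$, with $C\in\{A,B\}$ and $C'$ nonempty, associate the suffix of length $\ell+1$ of $VC'$. It is enough to show that this map is injective. Suppose that $C=C'C''$ and $E=E'E''$ give the same word. Its last $n$ letters determine the continuation up to the end of the current piece, so $C''=E''$. Then $VC$ and $VE$ have a common suffix of length $\ell+1$. The maximality of $V$ forces $C=E$, and hence $C'=E'$. This proves \eqref{eq:AB}.

We may assume that $|A|\le|B|$. By \eqref{eq:AB}, we have
\[
|A|\le(1-\gamma/2)(\ell+1)\le\ell-\gamma n/3.
\]
Consider the first cut at distance at least $\ell$ from the end of $U$, and the two pieces that follow it. Both are preceded by $V$, and they end within the first $3n+4n+2n+4n=13n$ letters. If one of them is $A$, the factor $VA$ satisfies (b) with $t=|A|$. Otherwise, the factor $VBB$ satisfies (b) with $t=|B|$.
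\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:sturm}}

Assume that $\xi$ is not a Liouville number, and set $\mu=w_1(\xi)+1$.

We first check (R). Given a large $N$, choose $n$ as in \eqref{eq:n} with $x=N/13$. Suppose that the factor given by Lemma~\ref{lem:words}(b) starts with $u_{i+1}$, and set $q=b^t-1$. Then $qb^i\le b^N$. The fractional parts of $b^i\xi$ and $b^{i+t}\xi$ share at least their first $t+\gamma n/3$ digits, so
\[
\|qb^i\xi\|\le b^{-t-\gamma n/3}\le q^{-1}b^{-\gamma^2N/156}.
\]
By the definition of $\mu$, we also have $\|k\xi\|\ge b^{-\mu N}$ for all integers $1\le k\le b^N$ once $N$ is large. Thus (R) holds with $\delta=\gamma^2/156$.

We now check (S). Choose $n$ as in \eqref{eq:n} with $x=\eps N/7$, and apply Lemma~\ref{lem:words}(a). Let $[U]$ be the integer with digits $U$, and set $\alpha=0.AAA\cdots$, $\beta=0.BBB\cdots$, and $n_j=|C_1\cdots C_j|$, with $n_0=0$. Then
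\[
b^{|U|}\xi=[U]+\alpha+(\beta-\alpha)\phi,\qquad\text{where }
\phi=\sum_{j:\,C_j=B}\bigl(b^{-n_{j-1}}-b^{-n_j}\bigr).
\]
Multiplying by $(b^{|A|}-1)(b^{|B|}-1)$, we obtain $D\xi=r+s\phi$, with integers $D\ge1$, $r$, and $s$ of absolute value at most $b^{7n}\le b^{\eps N}$. Since $\xi$ is irrational, $s\neq0$. After telescoping, $\phi=\sum_{k\ge0}(-1)^kb^{-e_k}$, where $e_0<e_1<\cdots$ are the endpoints of the maximal runs of the piece $B$. We have
\[
e_{k+2}-e_k\ge|A|+|B|>n\ge\gamma\eps N/28.
\]
The number of indices $k$ with $e_k\le(\eps+1/\eps)N$ is therefore bounded in terms of $\gamma$ and $\eps$. The other terms contribute at most $b^{-N/\eps}$ to $s\phi$. Thus (S) holds.

Theorem~\ref{thm:main} gives
\[
w_d(\xi)\le156\,c\,\gamma^{-2}\bigl(d+w_1(\xi)+1\bigr)\qquad\text{for every }d\ge1,
\]
and $\xi$ is an $S$-number. The assertion about Sturmian numbers follows from this and from \cite[Thm.~3.1]{AB11}, as recalled in the introduction.\qed

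\begin{thebibliography}{99}

\bibitem{AB10} B. Adamczewski and Y. Bugeaud, \emph{Mesures de transcendance et aspects quantitatifs de la m\'ethode de Thue--Siegel--Roth--Schmidt}, Proc. London Math. Soc. \textbf{101} (2010), 1--26.

\bibitem{AB11} B. Adamczewski and Y. Bugeaud, \emph{Nombres r\'eels de complexit\'e sous-lin\'eaire : mesures d'irrationalit\'e et de transcendance}, J. Reine Angew. Math. \textbf{658} (2011), 65--98.

\bibitem{AF} B. Adamczewski and C. Faverjon, \emph{A Liouville-type inequality for values of Mahler $M$-functions}, arXiv:2604.08208 (2026).

\bibitem{Am} M. Amou, \emph{Approximation to certain transcendental decimal fractions by algebraic numbers}, J. Number Theory \textbf{37} (1991), 231--241.

\bibitem{AR} P. Arnoux and G. Rauzy, \emph{Repr\'esentation g\'eom\'etrique de suites de complexit\'e $2n+1$}, Bull. Soc. Math. France \textbf{119} (1991), 199--215.

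\bibitem{AIM} K. Astala, T. Iwaniec, and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

\bibitem{Ba} A. Baker, \emph{On Mahler's classification of transcendental numbers}, Acta Math. \textbf{111} (1964), 97--120.

\bibitem{Be} L. Bers, \emph{Fiber spaces over Teichm\"uller spaces}, Acta Math. \textbf{130} (1973), 89--126.

\bibitem{BR} L. Bers and H. L. Royden, \emph{Holomorphic families of injections}, Acta Math. \textbf{157} (1986), 259--286.

\bibitem{Bu} Y. Bugeaud, \emph{Approximation by algebraic numbers}, Cambridge Tracts in Mathematics 160, Cambridge University Press, 2004.

\bibitem{Bun} P. Bundschuh, \emph{\"Uber eine Klasse reeller transzendenter Zahlen mit explizit angebbarer $g$-adischer und Kettenbruch-Entwicklung}, J. Reine Angew. Math. \textbf{318} (1980), 110--119.

\bibitem{Ch} D. G. Champernowne, \emph{The construction of decimals normal in the scale of ten}, J. London Math. Soc. \textbf{8} (1933), 254--260.

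\bibitem{CZ} P. Corvaja and U. Zannier, \emph{Some new applications of the Subspace Theorem}, Compositio Math. \textbf{131} (2002), 319--340.

\bibitem{FM} S. Ferenczi and C. Mauduit, \emph{Transcendence of numbers with a low complexity expansion}, J. Number Theory \textbf{67} (1997), 146--161.

\bibitem{Ga} A. I. Galochkin, \emph{A transcendence measure for the values of functions satisfying certain functional equations}, Mat. Zametki \textbf{27} (1980), 175--183.

\bibitem{Gas} C. Gasbarri, \emph{The strong abc conjecture over function fields (after McQuillan and Yamanoi)}, Ast\'erisque \textbf{326} (2009), 219--256.

\bibitem{Gr} P. A. Griffiths, \emph{Complex-analytic properties of certain Zariski open sets on algebraic varieties}, Ann. of Math. \textbf{94} (1971), 21--51.

\bibitem{He} J. A. Hempel, \emph{The Poincar\'e metric on the twice punctured plane and the theorems of Landau and Schottky}, J. London Math. Soc. \textbf{20} (1979), 435--445.

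\bibitem{LZZ} K. Liu, L. Zhang, and S. Zhang, \emph{A curvature proof of Vojta's geometric height inequality}, arXiv:2612.33126 (2026).

\bibitem{Lo} M. Lothaire, \emph{Algebraic combinatorics on words}, Cambridge University Press, 2002.

\bibitem{Ma37} K. Mahler, \emph{Arithmetische Eigenschaften einer Klasse von Dezimalbr\"uchen}, Proc. Kon. Nederl. Akad. Wetensch. \textbf{40} (1937), 421--428.

\bibitem{Ng} Q.-K. Nguyen, \emph{Transcendence and measures via the refined Diophantine exponent}, arXiv:2605.30606 (2026).

\bibitem{Ri} D. Ridout, \emph{Rational approximations to algebraic numbers}, Mathematika \textbf{4} (1957), 125--131.

\bibitem{Sc} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. \textbf{190} (2012), 1--56.

\bibitem{Sl} Z. S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. \textbf{111} (1991), 347--355.

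\bibitem{St} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. \textbf{368} (1986), 134--141.

\bibitem{Uc} S. Uchiyama, \emph{Rational approximations to algebraic functions}, J. Fac. Sci. Hokkaido Univ. Ser. I \textbf{15} (1961), 173--192.

\bibitem{Ya04} K. Yamanoi, \emph{The second main theorem for small functions and related problems}, Acta Math. \textbf{192} (2004), 225--294.

\bibitem{Ya13} K. Yamanoi, \emph{Zeros of higher derivatives of meromorphic functions in the complex plane}, Proc. London Math. Soc. \textbf{106} (2013), 703--780.

\bibitem{Ye} S.-K. Yeung, \emph{Geometry of domains with the uniform squeezing property}, Adv. Math. \textbf{221} (2009), 547--569.

\end{thebibliography}

\end{document}
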